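\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\Qf}{\mathfrak{Q}}
\newcommand{\Ks}{K^{\mathrm{s}}}
\newcommand{\Kl}{K^{\mathrm{l}}}
\newcommand{\Qs}{\Qf^{\mathrm{s}}}
\newcommand{\Ql}{\Qf^{\mathrm{l}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\p}{\partial}

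\begin{document}

\title[Entropic stability of the planar Coulomb mean-field limit]{On the Entropic Stability of the Mean-Field Limit from Planar Point Charges to the Vlasov--Poisson Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The two-dimensional Vlasov--Poisson equation was recently derived from Newtonian point charges by Duerinckx and Jabin, using a duality method. We study whether this limit is \emph{stable}: does it survive correlations in the initial data, and how rare are the configurations for which it fails? For bounded forces, such questions are answered by a relative entropy estimate of Jabin and Wang. We prove an estimate of this kind for the repulsive Coulomb force on $\T^2$, with no cutoff, no noise, and no monokinetic assumption. On any finite time interval, the logarithm of the ratio between the $N$-particle density and the tensorized Vlasov solution changes by at most $C(m+\log N)$, outside a set of probability $e^{-m}$, for all $m\leq N^\theta$ with $\theta<1/16$. Consequently, chaos propagates in total variation for every symmetric initial law with relative entropy at most $N^\theta$, and linear statistics of independent data have exact Gaussian tails up to a power of $N$. The proof rests on a time-integrated commutator estimate for velocity-dependent vector fields, in which slow encounters among many particles are controlled by an interaction Morawetz inequality.
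\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
Consider $N$ identical point charges on $\T^2=\R^2/\Z^2$ in the mean-field scaling,
\begin{equation}\label{eq:New}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\neq i}K(x_i-x_j),\qquad K=-\nabla g,\quad -\Delta g=\delta_0-1.
\end{equation}
We write $z_i=(x_i,v_i)$ and $Z=(z_1,\dots,z_N)$. By conservation of energy, \eqref{eq:New} defines a global flow on configurations with distinct positions. This flow preserves Lebesgue measure. If the $z_i(0)$ are nearly independent with law $f_0$, the empirical measure $\mu_N^t=\frac1N\sum_i\delta_{z_i(t)}$ is expected to follow the \emph{Vlasov--Poisson equation}
\begin{equation}\label{eq:VP}
\p_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K\ast\rho,\qquad \rho=\int_{\R^2} f\,dv.
\end{equation}

For Lipschitz forces, this limit goes back to Braun and Hepp \cite{BH} and Dobrushin \cite{Dob}. Hauray and Jabin \cite{HJ} treated singularities $|x|^{-\alpha}$ with $\alpha<1$, just short of the planar Coulomb force. Coulomb forces with an $N$-dependent cutoff are considered in \cite{LP,FP}, and systems with velocity diffusion in \cite{BJS,FW}. For \emph{monokinetic} data, Duerinckx and Serfaty \cite[Appendix]{Ser} handled the exact force by means of a modulated energy.

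Results for the exact force and data with a spread of velocities are very recent. Extending the duality method of \cite{BDJ}, Duerinckx and Jabin \cite{DJ} gave the first derivation of \eqref{eq:VP} from planar point particles, for both signs of the force. Nam and Nguyen \cite{NN} developed a weighted duality method for more singular forces. In three dimensions, He and Lin \cite{HL1,HL2} proved the limit for independent data on a short time interval, outside a set whose probability is bounded by a negative power of $N$.

For milder forces, one knows not only that the limit holds but that it is stable. Let $F_N^t$ denote the density of $Z(t)$, and let $H(F|G)=\int F\log(F/G)$ be the relative entropy, \emph{not} divided by $N$. When $K$ is bounded and $f$ is suitably regular, Jabin and Wang \cite{JW} proved that
\begin{equation}\label{eq:JW}
H(F_N^t|f_t^{\otimes N})\leq C_t\big(1+H(F_N^0|f_0^{\otimes N})\big).
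\end{equation}
Such a bound applies to strongly correlated data. For instance, it applies to $f_0^{\otimes N}$ conditioned on an arbitrary event of probability $e^{-m}$, whose relative entropy is $m$. To reach $m$ equal to a power of $N$, one must therefore show that the exceptional initial configurations have stretched-exponentially small probability. To our knowledge, no such estimate has been available for the system \eqref{eq:New} outside the monokinetic regime.

The argument of \cite{JW} does not extend directly. It uses an exponential moment of the instantaneous entropy production, and for the Coulomb force this moment is in general infinite, because $e^{c/|x|}$ is not integrable.

\subsection{Statement of main results}
Throughout, $T>0$ is arbitrary and $f$ is a smooth, positive solution of \eqref{eq:VP} on $[0,T]$ with unit mass. We assume that for some $A\geq1$,
\begin{equation}\label{eq:H}
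f_t(x,v)\leq Ae^{-|v|^2/A},\qquad |\nabla_{x,v}^k\log f_t(x,v)|\leq A\jp v\quad(k=1,2,3),
\end{equation}
where $\jp v=(1+|v|^2)^{1/2}$. Along a solution of \eqref{eq:New}, we define the \emph{entropy defect}
\begin{equation}\label{eq:D}
\Df_N(t)\coloneqq\sum_{i=1}^N\Big(\log f_0(z_i(0))-\log f_t(z_i(t))\Big).
\end{equation}
By Liouville's theorem, for every initial density $F_N^0$,
\begin{equation}\label{eq:Liou}
\frac{F_N^t}{f_t^{\otimes N}}(Z(t))=e^{\Df_N(t)}\,\frac{F_N^0}{f_0^{\otimes N}}(Z(0)).
\end{equation}
Our main result is an exponential tail bound for $\Df_N$. We write $\Pb$ for probability when $Z(0)$ has law $f_0^{\otimes N}$.

\begin{thm}\label{thm:main}
Assume \eqref{eq:H}, and let $0<\theta<\frac1{16}$. There exist $C=C(A,T)$ and $N_0=N_0(A,T,\theta)$ such that for all $N\geq N_0$ and $1\leq m\leq N^\theta$,
\begin{equation}\label{eq:main}
\Pb\Big(\sup_{0\leq t\leq T}|\Df_N(t)|>C(m+\log N)\Big)\leq e^{-m}.
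\end{equation}
\end{thm}

The first consequence is stability with respect to the initial law. We denote the $k$-particle marginal of $F_N^t$ by $F_{N,k}^t$.

\begin{cor}\label{cor:chaos}
Assume \eqref{eq:H}, and let $0<\theta<\frac1{16}$. There exist $C=C(A,T)$ and $N_0=N_0(A,T,\theta)$ such that the following holds for $N\geq N_0$, $1\leq m\leq N^\theta$, and every symmetric probability density $F_N^0$.
\begin{enumerate}[(i)]
\item For all $1\leq k\leq N$,
\[
\sup_{0\leq t\leq T}\|F_{N,k}^t-f_t^{\otimes k}\|_{L^1}\leq C\,\frac{1+H(F_N^0|f_0^{\otimes N})}{m}+C\sqrt{\frac{k(m+\log N)}{N}}.
\]
\item If $F_N^0\leq e^mf_0^{\otimes N}$, then $\sup_{0\leq t\leq T}H(F_N^t|f_t^{\otimes N})\leq C(m+\log N)$.
\end{enumerate}
In particular, if $H(F_N^0|f_0^{\otimes N})=o(N^\theta)$, then chaos propagates in total variation for $k=o(N^{1-\theta})$ particles.
\end{cor}

The second consequence identifies the probability of rare fluctuations. Given $t\in(0,T]$ and $\psi\in C_b^2(\T^2\times\R^2)$, let $(\psi_s)_{0\leq s\leq t}$ solve the adjoint linearized equation
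\begin{equation}\label{eq:dual}
\p_s\psi_s+v\cdot\nabla_x\psi_s+E\cdot\nabla_v\psi_s+\int K(x'-x)\cdot\nabla_v\psi_s(z')f_s(z')\,dz'=0,\qquad\psi_t=\psi.
\end{equation}

\begin{cor}\label{cor:tail}
Assume \eqref{eq:H}, and suppose that the variance $\sigma^2$ of $\psi_0$ under $f_0$ is positive. Let $\overline\Phi(y)=(2\pi)^{-1/2}\int_y^\infty e^{-s^2/2}ds$. Then for every $0<\gamma<\frac1{32}$,
\[
\sup_{0\leq y\leq N^\gamma}\left|\frac{\Pb\big(\sqrt N\int\psi\,d(\mu_N^t-f_t)\geq\sigma y\big)}{\overline\Phi(y)}-1\right|\xrightarrow[N\to\infty]{}0.
\]
\end{cor}

\begin{remark}
Condition \eqref{eq:H} involves no smallness. If it holds at $t=0$, it persists with a larger $A$ for as long as $E$ is smooth. Indeed, $\log f$ is transported by the characteristic flow, which then has bounded derivatives and changes velocities by a bounded amount. In two dimensions, smooth solutions are global; see \cite{UO} for the classical whole-space theory. An example of admissible data is $f_0=(2\pi)^{-1}\rho_0(x)e^{-|v-u_0(x)|^2/2}$, with any smooth probability density $\rho_0>0$ and any smooth $u_0$.
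\end{remark}

\begin{remark}
The estimate \eqref{eq:JW} for bounded forces covers all initial entropies $o(N)$. We do not reach that range, and we do not claim that $\frac1{16}$ is optimal. Our proof uses both the repulsive sign and the logarithmic form of the potential. It does not apply to gravitation or to the Coulomb force in three dimensions.
\end{remark}

\subsection{Comments on the proof}
For a vector field $\varphi(t,x,v)$ and a configuration $Z$ with empirical measure $\mu_N$, define the \emph{kinetic commutator}
\begin{equation}\label{eq:Q}
\Qf_t[\varphi](Z)\coloneqq N\iint_{x\neq x'}\varphi(t,z)\cdot K(x-x')\,d(\mu_N-f_t)^{\otimes2}(z,z').
\end{equation}
Since $\int\nabla_vf\,dv=0$, equations \eqref{eq:New} and \eqref{eq:VP} give
\begin{equation}\label{eq:dD}
\frac{d}{dt}\Df_N(t)=-\sum_{i=1}^N\nabla_v\log f_t(z_i)\cdot\big(\dot v_i-E(t,x_i)\big)=-\Qf_t[\nabla_v\log f](Z(t)).
\end{equation}
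As $K$ is odd, $\varphi(t,z)$ may be replaced in \eqref{eq:Q} by $\frac12(\varphi(t,z)-\varphi(t,z'))$. If $\varphi$ does not depend on $v$, this difference cancels the singularity of $K$. One then has the renormalized commutator of the modulated-energy method, which can be estimated configuration by configuration; see \cite[Proposition 1.1]{Ser}, and \cite{Ros} for a periodic version with an improved additive error. The symmetrization, and the truncation at a scale that balances two errors, are techniques from those works. If $\varphi$ depends on $v$, the singularity $|v-v'|/|x-x'|$ remains, and we estimate only the time integral of $\Qf$.

We stop the dynamics when $|\Df_N|$ reaches $m$. Until then, the law of $Z(t)$ is at most $e^mf_t^{\otimes N}$. The goal is to show that $\int_s^t\Qf=O(m(t-s)+1)$, so that $|\Df_N|$ needs a time of order one to double. We split the force at distance $r=m/N$. The long-range part is a degenerate $U$-statistic of size $O(m)$. For the short-range part, the density bound shows that no two particles come closer than $e^{-4m}$. A fast encounter then contributes $O(1/N)$, because the logarithmic impulses on approach and departure cancel. There are $O(Nm)$ such encounters per unit time, which gives the desired order.

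The main difficulty comes from slow encounters. At probability $e^{-m}$, one cannot exclude clusters of polynomially many particles with nearby velocities, and these may scatter off one another repeatedly through large angles. Proposition \ref{prop:cluster} bounds the total effect of any such cluster, with a loss that is only polynomial in its size. Its proof combines a particle version of the interaction Morawetz inequality \cite{CKSTT} with the merging of discs, familiar from Ginzburg--Landau theory \cite{Jer,San}, which we perform in velocity space. Related ideas appear in \cite{NN}, where a Morawetz-type estimate is used to bound cumulants, and in \cite{HL1}, where repulsion bounds the duration of close encounters within small groups.

\subsection{Organization of article}
Section \ref{sec:pre} fixes notation, states the probabilistic results that we quote, and treats a single passage of two particles. Section \ref{sec:comm} contains the cluster bound, the estimates for independent particles, and the commutator estimate. The main results are deduced in Section \ref{sec:MR}.

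\section{Preliminaries}\label{sec:pre}

\subsection{Notation}
We write $X\lesssim Y$ if $X\leq CY$, where $C$ depends only on $A$ and $T$. In Lemma \ref{lem:pass} and Proposition \ref{prop:cluster}, the implicit constants are absolute. For $x\in\T^2$, $|x|$ is the distance to the origin. We abbreviate $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$, and $u^\perp$ is the rotation of $u\in\R^2$ by a right angle.

A locally Lipschitz field $\varphi:[0,T]\times\T^2\times\R^2\to\R^2$ is \emph{admissible} if, almost everywhere,
\[
|\varphi|+|\nabla_{x,v}\varphi|\leq\jp v,\qquad|\p_t\varphi|\leq\jp v^2.
\]
In that case, with $\omega=\jp v+\jp{v'}$,
\begin{equation}\label{eq:Lip}
|\varphi(t,z)-\varphi(t',z')|\lesssim\omega\big(|x-x'|+|v-v'|\big)+\omega^2|t-t'|.
\end{equation}
By \eqref{eq:H}, $\rho$ and $E$ are bounded in $C^3(\T^2)$. Differentiating the transport equation for $\log f$ in $v$, we see that $\nabla_v\log f$ is a constant multiple of an admissible field.

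\subsection{Probabilistic inequalities}
We use the exponential inequality for degenerate $U$-statistics of Gin\'e, Lata\l a, and Zinn \cite{GLZ}; see also \cite{HR}.

\begin{lemma}\label{lem:U}
There is an absolute constant $L$ with the following property. Let $z_1,\dots,z_N$ be independent with law $\nu$. Let $h$ be a bounded symmetric kernel with $\int h(z,z')\,d\nu(z')=0$ for all $z$, and let $\|h\|_{\mathrm{op}}$ be its operator norm on $L^2(\nu)$. Then for every $u>0$, with probability at least $1-Le^{-u}$,
\[
\frac1N\Big|\sum_{i\neq j}h(z_i,z_j)\Big|\leq L\Big(\|h\|_{L^2(\nu\otimes\nu)}u^{1/2}+\|h\|_{\mathrm{op}}u+\frac{\sup_z\|h(z,\cdot)\|_{L^2(\nu)}}{\sqrt N}u^{3/2}+\frac{\|h\|_{\infty}}{N}u^2\Big).
\]
\end{lemma}

We also use Cram\'er's theorem \cite[Chapter VIII]{Pet}. If $\xi_1,\xi_2,\dots$ are bounded, independent, and identically distributed, with mean $0$ and variance $1$, then
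\begin{equation}\label{eq:Cramer}
\Pb\Big(N^{-1/2}\sum_{i=1}^N\xi_i\geq y\Big)=(1+o(1))\overline\Phi(y),\qquad\text{uniformly for }-1\leq y\leq N^{1/7}.
\end{equation}
Finally, for probability densities $F,G$ and an event $B$ with $0<G(B)<1$, we have the entropy inequality
\begin{equation}\label{eq:ent}
F(B)\leq\frac{H(F|G)+\log2}{\log(1/G(B))}.
\end{equation}

\subsection{The Coulomb force}
The kernel $K$ is odd and smooth away from the origin, and $K(x)-\frac{x}{2\pi|x|^2}$ is bounded near the origin. For $0<r<\frac14$, we write
\begin{equation}\label{eq:split}
K=\Ks+\Kl,\qquad\Ks(x)\coloneqq\frac{x}{2\pi|x|^2}\one_{|x|<r},\qquad|\Kl(x)|\lesssim\frac1{\max\{r,|x|\}}.
\end{equation}
We regard $\Ks$ as a kernel on either $\T^2$ or $\R^2$. The splitting is used only in estimates; the dynamics is never modified.

\begin{lemma}\label{lem:pass}
Let $\ell\geq1$, let $I$ be a compact interval, and let $x\in C^1(I;\R^2)$ satisfy $|x|\geq e^{-\ell}$.
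\begin{enumerate}[(i)]
\item If $\dot x\cdot e\geq d>0$ on $I$ for a fixed unit vector $e$, then $\int_I|\Ks(x)|\,dt\lesssim\ell/d$.
\item If $|\dot x-u|\leq\delta\leq|u|/2$ on $I$ for a fixed vector $u\neq0$, then
\[
|u|\,\Big|\int_I\Ks(x)\,dt\Big|\lesssim1+\frac{\ell\delta}{|u|}+\ell\sum_{t\in\p I}\one_{|x(t)|<r}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|x|$ attain its minimum $\beta$ at $t_0\in I$. Under the hypothesis of (i), we have $d|t-t_0|\leq|x(t)-x(t_0)|\leq2|x(t)|$. Hence
\begin{equation}\label{eq:esc}
|x(t)|\geq\tfrac13\big(\beta+d|t-t_0|\big),
\end{equation}
and $\Ks(x(t))$ vanishes unless $d|t-t_0|\leq1$. The integral in (i) is therefore $\lesssim d^{-1}\log(1+1/\beta)\lesssim\ell/d$.

Under the hypothesis of (ii), both (i) and \eqref{eq:esc} hold with $d=|u|/2$. For the longitudinal component, we have almost everywhere
\[
u\cdot\Ks(x)=-\frac1{2\pi}\frac{d}{dt}\log_+\frac r{|x|}+(u-\dot x)\cdot\Ks(x).
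\]
The first term produces the boundary contribution. The integral of the second is $O(\ell\delta/|u|)$ by (i). For the transverse component, $|u^\perp\cdot x(t)|\leq|u|(\beta+\delta|t-t_0|)$, so \eqref{eq:esc} gives
\[
|u^\perp\cdot\Ks(x(t))|\lesssim\frac{|u|\beta}{(\beta+|u||t-t_0|)^2}+\delta|\Ks(x(t))|.
\]
The integral of the right-hand side is $\lesssim1+\ell\delta/|u|$.
\end{proof}

\section{The kinetic commutator}\label{sec:comm}

\subsection{Clusters of repelling particles}
The following estimate is deterministic. It makes no assumption on the initial velocities or on the number of encounters.

\begin{prop}\label{prop:cluster}
Let $\ell\geq1$ and $\kappa\coloneqq\sqrt{\ell/N}$. Suppose that $n$ particles in $\R^2$ satisfy, on $[t_0,t_1]$,
\[
\dot x_i=v_i,\qquad\dot v_i=\sum_{j\neq i}k_{ij}+a_i,\qquad k_{ij}\coloneqq\frac1N\Ks(x_{ij}).
\]
Assume that $|x_{ij}|\geq e^{-\ell}$ for $i\neq j$, and that $\int_{t_0}^{t_1}|a_i|\,dt\leq\kappa$ for all $i$. Then
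\begin{equation}\label{eq:cluster}
\max_i\sup_{t_0\leq t\leq t_1}|v_i(t)-v_i(t_0)|\lesssim n^4\kappa,\qquad\int_{t_0}^{t_1}\sum_{i\neq j}|k_{ij}||v_{ij}|\,dt\lesssim n^6\kappa^2.
\end{equation}
\end{prop}

\begin{proof}
Set $W=Mn^3\kappa$, where $M\geq1$ is an absolute constant to be chosen. Until that choice is made, implicit constants do not depend on $M$. We put $k_{ii}=0$.

\emph{Step 1: Velocity classes.} Start with the closed discs $\overline B(v_i(t_0),2W)$. Whenever two discs meet, replace them by one disc that contains both and whose radius is at most the sum of their radii. This procedure ends with disjoint discs $\overline B(c_\alpha,R_\alpha)$ satisfying $\sum_\alpha R_\alpha\leq2nW$. Let $S_\alpha$ be the set of labels whose original disc lies in $\overline B(c_\alpha,R_\alpha)$, and let $n_\alpha=\#S_\alpha$. Then $|v_i(t_0)-c_\alpha|\leq R_\alpha-2W$ for $i\in S_\alpha$.

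Let $I=[t_0,t_*]\subset[t_0,t_1]$ be the maximal interval on which
\begin{equation}\label{eq:boot}
|v_i-c_\alpha|\leq R_\alpha-W\qquad\text{for all $\alpha$ and all $i\in S_\alpha$}.
\end{equation}

\emph{Step 2: Forces between classes.} Let $i\in S_\alpha$ and $j\in S_{\alpha'}$ with $\alpha\neq\alpha'$. Put
\[
e=\frac{c_\alpha-c_{\alpha'}}{|c_\alpha-c_{\alpha'}|},\qquad d=|c_\alpha-c_{\alpha'}|-R_\alpha-R_{\alpha'}+2W\geq2W.
\]
On $I$, we have $v_{ij}\cdot e\geq d$ and $|v_{ij}|\leq d+4nW\leq3nd$. By Lemma \ref{lem:pass}(i),
\begin{equation}\label{eq:inter}
\int_I|k_{ij}|\,dt\lesssim\frac{\kappa^2}{W},\qquad\int_I|k_{ij}||v_{ij}|\,dt\lesssim n\kappa^2.
\end{equation}
For $i\in S_\alpha$, let $\tilde a_i=a_i+\sum_{j\notin S_\alpha}k_{ij}$. If $M$ is large, it follows that $\int_I|\tilde a_i|\,dt\leq2\kappa$.

\emph{Step 3: The Morawetz inequality within a class.} Fix $\alpha$. In this step and the next, all labels belong to $S_\alpha$. For $\eta>0$, let $\chi_\eta(x)=(\eta^2+|x|^2)^{1/2}$. This function is even and convex, with $|\nabla\chi_\eta|\leq1$ and $\nabla^2\chi_\eta\geq\eta^2\chi_\eta^{-3}\,\mathrm{Id}$. Define
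\[
\mathcal M_\eta=\sum_{i,j}\nabla\chi_\eta(x_{ij})\cdot v_{ij}.
\]
By \eqref{eq:boot}, $|\mathcal M_\eta|\leq4n_\alpha^2nW$ on $I$. Using $k_{il}=-k_{li}$, we compute
\[
\dot{\mathcal M}_\eta=\sum_{i,j}\nabla^2\chi_\eta(x_{ij})v_{ij}\cdot v_{ij}+\sum_{i,j,l}\big(\nabla\chi_\eta(x_{ij})-\nabla\chi_\eta(x_{lj})\big)\cdot k_{il}+2\sum_{i,j}\nabla\chi_\eta(x_{ij})\cdot\tilde a_i.
\]
The vector $k_{il}$ is a nonnegative multiple of $x_{ij}-x_{lj}$. By convexity, every term of the triple sum is therefore nonnegative. We keep those with $j=l$ and integrate in time, which gives
\begin{equation}\label{eq:Mor}
\int_I\sum_{i,j}\Big(\frac{\eta^2|v_{ij}|^2}{\chi_\eta(x_{ij})^3}+\frac{|x_{ij}|}{\chi_\eta(x_{ij})}|k_{ij}|\Big)dt\lesssim n_\alpha^2nW.
\end{equation}
The choice $\eta=e^{-\ell}$ yields
\[
\int_I\sum_{i,j}|k_{ij}|\,dt\lesssim n_\alpha^2nW.
\]
Next, sum \eqref{eq:Mor} over $\eta=e^{-q}$, for integers $0\leq q\leq\ell+1$. Whenever $e^{-\ell}\leq|x|\leq1$, one of these values satisfies $\eta^2\chi_\eta(x)^{-3}\gtrsim1/|x|$. Thus
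\[
\int_I\sum_{i,j}|k_{ij}||v_{ij}|^2\,dt\lesssim\frac\ell N\,n_\alpha^2nW.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:intra}
\int_I\sum_{i,j}|k_{ij}||v_{ij}|\,dt\lesssim\kappa\,n_\alpha^2nW.
\end{equation}

\emph{Step 4: The classes persist.} Let $\zeta(v)$ be the squared distance from $v$ to $\overline B(c_\alpha,R_\alpha-2W)$. Since this set is convex, $\nabla\zeta$ is $2$-Lipschitz. We have $\zeta(v_i(t_0))=0$, and condition \eqref{eq:boot} says exactly that $\zeta(v_i)\leq W^2$. In particular, $|\nabla\zeta(v_i)|\leq2W$ on $I$. Now
\[
\frac d{dt}\sum_i\zeta(v_i)=\frac12\sum_{i,j}\big(\nabla\zeta(v_i)-\nabla\zeta(v_j)\big)\cdot k_{ij}+\sum_i\nabla\zeta(v_i)\cdot\tilde a_i.
\]
By \eqref{eq:intra} and Step 2, we obtain on $I$
\[
\sum_i\zeta(v_i)\lesssim\kappa n^3W+\kappa nW\lesssim\frac{W^2}M.
\]
Fix $M$ so large that the left-hand side is at most $W^2/2$. Then \eqref{eq:boot} is strict at $t_*$ for every class, so $t_*=t_1$.

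The first bound in \eqref{eq:cluster} now follows from \eqref{eq:boot} and $R_\alpha\leq2nW$. The second follows by summing \eqref{eq:inter} over pairs and \eqref{eq:intra} over classes.
\end{proof}

\subsection{Regular configurations}
For the rest of this section, we fix an admissible field $\varphi$ and a number $m$ with
\begin{equation}\label{eq:m}
10\log N\leq m\leq N^{1/16}.
\end{equation}
We take $N$ large in terms of $A$ and $T$, so that $m$ is large as well. The scales are
\begin{equation}\label{eq:scales}
r=\frac mN,\qquad\ell=4m,\qquad V=\sqrt{7Am},\qquad b=\frac1{m\sqrt N},\qquad w=\frac{m^{3/2}}{\sqrt N},\qquad\tau=\frac b{8V}.
\end{equation}
Note that $e^{-m}\leq N^{-10}$ and $3r\jp V\leq b$. With this value of $r$ in \eqref{eq:split}, we write $\Qf_t[\varphi]=\Qs_t+\Ql_t$, where
\begin{equation}\label{eq:Qs}
\Qs_t\coloneqq\frac1N\sum_{i\neq j}\varphi(t,z_i)\cdot\Ks(x_{ij})=\frac1{2N}\sum_{i\neq j}\big(\varphi(t,z_i)-\varphi(t,z_j)\big)\cdot\Ks(x_{ij}).
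\end{equation}

Given a configuration, join $i$ and $j$ by an edge if $|x_{ij}|\leq b$. The connected components of this graph are called \emph{clusters}. A set of labels is \emph{slow} if it contains $i\neq j$ with $|v_{ij}|\leq w$, and \emph{fast} otherwise.

\begin{mydef}\label{def:reg}
A configuration is \emph{regular at time $t$}, with constant $C_1$, if
\begin{enumerate}[(a)]
\item $\max_i|v_i|\leq V$;
\item every cluster has at most $m$ particles, and the slow clusters together have at most $C_1m$ particles;
\item $\max_i\frac1N\sum_{j\neq i}|\Kl(x_{ij})|\leq C_1$;
\item $\sum_{i\neq j}\jp{v_i}^2\one_{|x_{ij}|\leq3r\jp{v_i}}\leq C_1m^2$;
\item $|\Ql_t|\leq C_1m$.
\end{enumerate}
\end{mydef}

\begin{lemma}\label{lem:static}
There is $C_1=C_1(A)$ such that, for every $t\in[0,T]$, a configuration with law $f_t^{\otimes N}$ is regular at time $t$ with probability at least $1-e^{-4m}$.
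\end{lemma}

\begin{proof}
We suppress $t$. We establish (a)--(e) in turn, each time discarding an event of probability $O(e^{-5m})$.

(a) By \eqref{eq:H}, the probability of failure is $\lesssim Ne^{-V^2/A}=Ne^{-7m}$.

(b) There are $k^{k-2}$ trees on $k$ labels, and $Nb^2=m^{-2}$. The probability that some set of $k$ labels is connected is therefore at most
\[
\binom Nkk^{k-2}(Cb^2)^{k-1}\leq eN\,(C'/m^2)^{k-1}.
\]
For $k=\lfloor m\rfloor$, this is at most $e^{-5m}$. This proves the first assertion.

Let $\pi_k$ be the probability that a given set of $k\geq2$ labels is slow and induces a connected graph. Choosing a spanning tree and a slow pair, and using the Gaussian bound in \eqref{eq:H}, we get $\pi_k\leq C^kk^kb^{2(k-1)}w^2$. Since $Nw^2=m^3$,
\[
\sum_{k\geq2}e^k\binom Nk\pi_k\leq\sum_{k\geq2}C^km^{3-2(k-1)}\lesssim m.
\]
Let $n_*$ be the total size of the slow clusters. These clusters form a family of disjoint, slow, connected sets, and the corresponding events for disjoint sets of labels are independent. Summing over all such families gives
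\[
\E e^{n_*}\leq\prod_{\#S\geq2}\big(1+e^{\#S}\pi_{\#S}\big)\leq e^{Cm}.
\]
Markov's inequality proves the second assertion.

(c) Given $z_i$, the variables $Y_j=|\Kl(x_{ij})|/N$, $j\neq i$, are independent. They satisfy $mY_j\lesssim1$ and $\sum_j\E[Y_j\mid z_i]\lesssim1$. Hence $\E\exp(m\sum_jY_j)\leq e^{Cm}$. Markov's inequality and a union bound over $i$ give (c).

(d) Let
\[
d_i=\#\{j<i:|x_{ij}|\leq3r\jp{v_i}\},\qquad X_i=\jp{v_i}^2\min\{d_i,m\}.
\]
Convexity of the exponential gives
\[
\exp\Big(\frac{X_i}{2Am}\Big)\leq1+\frac{d_i}m\exp\Big(\frac{\jp{v_i}^2}{2A}\Big).
\]
By \eqref{eq:H}, the expectation of the right-hand side given $z_1,\dots,z_{i-1}$ is at most $1+CNr^2/m$. Iterating,
\[
\E\exp\Big(\frac1{2Am}\sum_iX_i\Big)\leq e^{CN^2r^2/m}=e^{Cm}.
\]
Thus $\sum_iX_i\lesssim m^2$ outside an event of probability $e^{-5m}$. When (a) and (b) hold, we have $d_i\leq m$, because $3r\jp V\leq b$. This bounds the terms of (d) with $j<i$. Reversing the order of the labels bounds the others.

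(e) Assume (a) and (d). Write $\varphi(z)\cdot K(x-x')=p_0+p_1+p_2$, where $p_0,p_1,p_2$ are the restrictions of this kernel to the sets
\[
\{|v|\leq V,\ |x-x'|\geq r\jp v\},\qquad\{|v|\leq V,\ |x-x'|<r\jp v\},\qquad\{|v|>V\},
\]
respectively. We estimate their contributions to \eqref{eq:Q}.

The kernel $p_2$ vanishes when $z$ is one of the particles. Its contribution is thus $\lesssim N\sup_{z'}\int|p_2(z,z')|f(z)\,dz\lesssim Ne^{-V^2/(2A)}\leq1$.

For $p_1$, we expand $(\mu_N-f)^{\otimes2}$. The term $\mu_N\otimes\mu_N$ gives
\[
\Qs+\frac1N\sum_{i\neq j}\varphi(z_i)\cdot\Kl(x_{ij})\one_{|x_{ij}|<r\jp{v_i}}.
\]
By (d), the second term here is $O(m^2/(Nr))=O(m)$. The two terms with $f$ in the first variable are $\lesssim N\sup_{z'}\int|p_1(z,z')|f(z)\,dz\lesssim Nr=m$. For the term $\mu_N\otimes f$, we use that $K$ is odd and $\rho$ is Lipschitz, which gives the bound $CNV(rV)^2\leq1$.

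It remains to treat $p_0$. Let $\tilde p$ be its symmetrization, and set
\[
h(z,z')=\iint\tilde p\;d(\delta_z-f)\otimes d(\delta_{z'}-f).
\]
Since $p_0$ vanishes when $x=x'$, its contribution equals $\frac1N\sum_{i,j}h(z_i,z_j)$, and $|h(z,z)|\lesssim V$. The terms with $i=j$ therefore contribute $O(V)=O(m)$. From
\[
|p_0(z,z')|\lesssim\frac{\jp v}{|x-x'|}\one_{|x-x'|\geq r\jp v}\one_{|v|\leq V},
\]
we obtain
\[
\|h\|_\infty\lesssim\frac1r,\qquad\|h\|_{L^2(f\otimes f)}\lesssim\sqrt{\log N},\qquad\sup_z\|h(z,\cdot)\|_{L^2(f)}\lesssim V\sqrt{\log N}.
\]
Moreover, $\|h\|_{\mathrm{op}}\leq\|p_0\|_{\mathrm{op}}\lesssim1$. Indeed, with all integrals taken against $f\otimes f$,
\[
\iint\frac{\jp v|\xi(z)||\xi'(z')|}{|x-x'|}\leq\Big(\iint\frac{|\xi(z)|^2}{|x-x'|}\Big)^{1/2}\Big(\iint\frac{\jp v^2|\xi'(z')|^2}{|x-x'|}\Big)^{1/2}\lesssim\|\xi\|_{L^2(f)}\|\xi'\|_{L^2(f)}.
\]
Lemma \ref{lem:U} with $u=5m$ now shows that, outside an event of probability $Le^{-5m}$,
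\[
\frac1N\Big|\sum_{i\neq j}h(z_i,z_j)\Big|\lesssim\sqrt{m\log N}+m+m^2\sqrt{\frac{\log N}N}+\frac{m^2}{Nr}\lesssim m.
\]
Altogether, $|\Qf-\Qs|\lesssim m$.
\end{proof}

\subsection{Commutator estimate}
Define
\[
T_m\coloneqq\min\big\{T,\ \inf\{t\in[0,T]:|\Df_N(t)|\geq m\}\big\},\qquad\inf\emptyset=\infty.
\]

\begin{prop}\label{prop:com}
There exist $C_0$ and $N_0$, depending only on $A$ and $T$, with the following property. Let $N\geq N_0$, let $m$ satisfy \eqref{eq:m}, and let $\varphi$ be admissible. Then, with $\Pb$-probability at least $1-e^{-m}$,
\begin{equation}\label{eq:com}
\Big|\int_s^t\Qf_{t'}[\varphi](Z(t'))\,dt'\Big|\leq C_0m(t-s)+1\qquad\text{for all }0\leq s\leq t\leq T_m.
\end{equation}
\end{prop}

We first identify the event on which \eqref{eq:com} will hold. A time $t$ is called \emph{regular} if $Z(t)$ is regular at time $t$.

\begin{lemma}\label{lem:event}
With $\Pb$-probability at least $1-e^{-m}$, the following three statements hold.
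\begin{enumerate}[(i)]
\item Every time $k\tau\in[0,T_m]$, with $k$ an integer, is regular.
\item The set of times in $[0,T_m]$ that are not regular has measure at most $e^{-m}$.
\item $|x_{ij}(t)|\geq e^{-\ell}$ for all $i\neq j$ and all $t\leq T_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:Liou}, for every $t\in[0,T]$ and every measurable $G\geq0$,
\begin{equation}\label{eq:dom}
\E\big[\one_{t\leq T_m}G(Z(t))\big]\leq e^m\int G\,f_t^{\otimes N}.
\end{equation}
By Lemma \ref{lem:static}, the probability that a given $t$ satisfies $t\leq T_m$ and is not regular is at most $e^{-3m}$. Hence (i) fails with probability at most $(1+T/\tau)e^{-3m}\leq e^{-2m}$. By Fubini's theorem and Markov's inequality, (ii) fails with probability at most $Te^{-2m}$.

If (iii) fails for a pair $i,j$, then either $|x_{ij}(0)|\leq2e^{-\ell}$, or
\[
\int_0^{T_m}|v_{ij}|\one_{|x_{ij}|\leq2e^{-\ell}}\,dt\geq e^{-\ell}.
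\]
The first alternative has probability $O(e^{-2\ell})$. By \eqref{eq:dom}, the integral in the second has expectation $O(e^{m-2\ell})$. Summing over pairs, (iii) fails with probability at most $CN^2e^{m-\ell}\leq e^{-2m}$. The three failure probabilities add up to at most $e^{-m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:com}]
We work on the event of Lemma \ref{lem:event}; the rest of the argument is deterministic. Fix a window $J=[k\tau,(k+1)\tau]\cap[0,T_m]$ with left endpoint $t_0=k\tau$. Clusters, and their classification as slow or fast, refer to the regular configuration $Z(t_0)$. Put $\omega_i=\jp{v_i(t_0)}$ and $\varphi_i(t)=\varphi(t,z_i(t))$. Let $I$ be any compact subinterval of $J$.

\emph{Step 1: The clusters remain separated.} Let $a_i=\frac1N\sum_{j\neq i}\Kl(x_{ij})$. We use Definition \ref{def:reg}(c) at regular times and $|a_i|\lesssim1/r$ at the other times. This gives
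\begin{equation}\label{eq:ai}
\int_J|a_i|\,dt\lesssim\tau+e^{-m}/r\lesssim\tau.
\end{equation}
In particular, this integral is at most $\kappa=\sqrt{\ell/N}$.

As long as all speeds are at most $2V$, each particle moves by at most $2V\tau=b/4$. Distinct clusters then stay at distance at least $b/2>r$, so $\Ks$ does not couple them. Each cluster has diameter at most $(m+1)b$ and can be lifted to $\R^2$. Proposition \ref{prop:cluster} applies to it and gives
\[
|v_i(t)-v_i(t_0)|\leq Cm^4\kappa\leq1.
\]
Since $V+1<2V$, a continuity argument shows that these statements hold on all of $J$. In particular, $\jp{v_i(t)}$ is comparable to $\omega_i$ on $J$.

Next, let $t\in J$. There is a regular time $t'\in[t_0,t]$ with $t-t'\leq2e^{-m}$. Between $t'$ and $t$, mutual distances change by at most $8Ve^{-m}\leq r$. Definition \ref{def:reg}(d) at time $t'$ therefore implies
\begin{equation}\label{eq:count}
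\sum_{i\neq j}(\omega_i+\omega_j)^2\one_{|x_{ij}(t)|\leq2r}\lesssim m^2\qquad\text{for every }t\in J.
\end{equation}

\emph{Step 2: Slow clusters.} By \eqref{eq:Lip}, $|\varphi_i-\varphi_j|\lesssim V(|v_{ij}|+|x_{ij}|)$. Also, $|x||\Ks(x)|\leq1$. By Proposition \ref{prop:cluster}, the pairs in a cluster of size $n$ contribute to $\int_I\Qs_t\,dt$ at most
\[
CV\Big(n^6\kappa^2+\frac{n^2\tau}N\Big)\lesssim\frac{m^{3/2}n^6}N
\]
in absolute value. The sizes of the slow clusters add up to at most $C_1m$. Their total contribution is thus $O(m^{15/2}/N)$.

\emph{Step 3: Fast clusters.} In a fast cluster, $u_{ij}\coloneqq v_{ij}(t_0)$ satisfies $|u_{ij}|>w$ for all $i\neq j$. As long as every velocity in the cluster has changed by at most $w/4$, Lemma \ref{lem:pass}(i) gives
\begin{equation}\label{eq:abs}
\int|\Ks(x_{ij})|\,dt\lesssim\frac m{|u_{ij}|}.
\end{equation}
Together with \eqref{eq:ai}, this yields
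\begin{equation}\label{eq:dv}
|v_i(t)-v_i(t_0)|\lesssim\tau+\frac{m^2}{Nw}\lesssim\frac wm.
\end{equation}
Since $m$ is large, \eqref{eq:abs} and \eqref{eq:dv} hold on all of $J$ by continuity.

We have $V\tau\leq w/m$, and $|x_{ij}(t_0)|\leq mb\leq w$ within the cluster. Hence \eqref{eq:Lip} and \eqref{eq:dv} give
\[
|\varphi_i(t)-\varphi_i(t_0)|\lesssim\omega_i\frac wm,\qquad|\varphi_i(t_0)-\varphi_j(t_0)|\lesssim(\omega_i+\omega_j)|u_{ij}|.
\]
In $\int_I(\varphi_i-\varphi_j)\cdot\Ks(x_{ij})\,dt$, replace $\varphi_i-\varphi_j$ by its value at $t_0$. By \eqref{eq:abs}, the error is $O(\omega_i+\omega_j)$. Then apply Lemma \ref{lem:pass}(ii) with $u=u_{ij}$ and $\delta=Cw/m$, for which $\ell\delta/|u|\lesssim1$. We obtain
\begin{equation}\label{eq:pair}
\Big|\int_I(\varphi_i-\varphi_j)\cdot\Ks(x_{ij})\,dt\Big|\lesssim(\omega_i+\omega_j)\Big(1+m\sum_{t\in\p I}\one_{|x_{ij}(t)|<r}\Big).
\end{equation}
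The left-hand side vanishes unless $|x_{ij}|<r$ somewhere in $I$. In that case, the pair either starts $I$ within distance $2r$ or crosses the annulus $r\leq|x|\leq2r$ during $I$. Therefore
\[
1\leq\sum_{t\in\p I}\one_{|x_{ij}(t)|\leq2r}+\frac1r\int_I|v_{ij}|\one_{|x_{ij}|\leq2r}\,dt.
\]
We substitute this for the term $1$ in \eqref{eq:pair}, use $|v_{ij}|\lesssim\omega_i+\omega_j$, and sum over pairs by means of \eqref{eq:count}. The total contribution of the fast clusters to $\int_I\Qs_t\,dt$ is
\[
\lesssim\frac1N\Big(m^3+\frac{m^2|I|}r\Big)=\frac{m^3}N+m|I|.
\]

\emph{Step 4: Summation.} An interval $[s,t]\subset[0,T_m]$ is covered by at most $2+(t-s)/\tau$ windows, and $1/\tau\lesssim m^{3/2}\sqrt N$. Steps 2 and 3 give
\[
\Big|\int_s^t\Qs_{t'}\,dt'\Big|\lesssim\Big(m+\frac{m^9}{\sqrt N}\Big)(t-s)+\frac{m^{15/2}}N.
\]
By \eqref{eq:m}, $m^9/\sqrt N\leq m$ and $m^{15/2}/N\leq N^{-1/2}$.

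At regular times, $|\Ql|\leq C_1m$. At the remaining times, all speeds are still at most $2V$, so $|\Ql|\lesssim NV/r\lesssim N^3$. Hence
\[
\int_s^t|\Ql_{t'}|\,dt'\lesssim m(t-s)+N^3e^{-m}.
\]
For large $N$, the terms not proportional to $t-s$ add up to at most $1$. This proves \eqref{eq:com}.
\end{proof}

\section{Proof of main results}\label{sec:MR}

\subsection{The entropy defect}
We prove Theorem \ref{thm:main}. Let $m_k=2^k(m+10\log N)$ for $k\geq0$, and suppose that $k\geq1$ satisfies $m_k\leq N^{1/16}$. We apply Proposition \ref{prop:com} to a constant multiple of $\nabla_v\log f$. By \eqref{eq:dD}, there is $C_2=C_2(A,T)$ such that, outside an event of probability $e^{-m_k}$,
\begin{equation}\label{eq:step}
|\Df_N(t)-\Df_N(s)|\leq C_2m_k(t-s)+C_2,\qquad0\leq s\leq t\leq T_{m_k}.
\end{equation}
Set $k_*=\lfloor4C_2T\rfloor+1$. Since $\theta<\frac1{16}$, we have $4C_2\leq m_k\leq N^{1/16}$ for all $0\leq k\leq k_*$ once $N$ is large. Thus \eqref{eq:step} holds for all $1\leq k\leq k_*$, outside an event of probability at most $\sum_{k\geq1}e^{-m_k}\leq e^{-m}$.

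Suppose that these inequalities hold and that $T_{m_{k_*}}<T$. The function $\Df_N$ is continuous and vanishes at $0$, so $|\Df_N(T_{m_k})|=m_k$ for every $k\leq k_*$. By \eqref{eq:step},
\[
\frac{m_k}2\leq C_2m_k\big(T_{m_k}-T_{m_{k-1}}\big)+\frac{m_k}4,\qquad1\leq k\leq k_*.
\]
Each of these $k_*$ time increments is therefore at least $1/(4C_2)$. Their sum exceeds $T$, which is a contradiction. Hence $T_{m_{k_*}}=T$, that is,
\[
\sup_{0\leq t\leq T}|\Df_N(t)|\leq2^{k_*}(m+10\log N).
\]
This proves \eqref{eq:main}.\qed

\subsection{Correlated initial data}
We prove Corollary \ref{cor:chaos}. For (i), put $H_0=H(F_N^0|f_0^{\otimes N})$. We may assume that $m\geq4(1+H_0)$, since the left-hand side is at most $2$. Let $B$ be the union of the exceptional set in \eqref{eq:main} and the set $\{F_N^0>e^mf_0^{\otimes N}\}$. This set is invariant under permutations of the labels, and $\Pb(B)\leq2e^{-m}$. By \eqref{eq:ent},
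\[
F_N^0(B)\leq\frac{H_0+\log2}{m-\log2}\leq\frac{2(1+H_0)}m\leq\frac12.
\]
Let $\widetilde F^0$ be $F_N^0$ conditioned on the complement of $B$, and let $\widetilde F^t$ be its evolution under \eqref{eq:New}. Then $\|\widetilde F^t-F_N^t\|_{L^1}=2F_N^0(B)$. By \eqref{eq:Liou},
\[
\widetilde F^t\leq2e^{C(m+\log N)}f_t^{\otimes N},\qquad\text{so}\qquad H(\widetilde F^t|f_t^{\otimes N})\lesssim m+\log N.
\]
Relative entropy with respect to a product measure is superadditive, and $\widetilde F^t$ is symmetric. Its $k$-particle marginal therefore has relative entropy $\lesssim(m+\log N)/\lfloor N/k\rfloor$. Pinsker's inequality and the triangle inequality give (i).

For (ii), identity \eqref{eq:Liou} gives
\begin{equation}\label{eq:Ht}
H(F_N^t|f_t^{\otimes N})\leq m+\int|\Df_N(t)|\,F_N^0.
\end{equation}
The density $f_t$ has unit mass and a Gaussian upper bound, so it is bounded below by a positive constant at some point with $|v|\lesssim1$. The gradient bound in \eqref{eq:H} then implies $|\log f_t|\lesssim\jp v^2$. Energy is conserved and $g$ is bounded below, so
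\[
|\Df_N(t)|\lesssim N+\sum_i|v_i(0)|^2+\frac1N\sum_{i\neq j}|g(x_{ij}(0))|.
\]
Since $g\in L^2(\T^2)$, it follows that $\E|\Df_N(t)|^2\lesssim N^2$.

Apply Theorem \ref{thm:main} with $m'=2m+2\log N$ and a slightly larger $\theta$, and call its exceptional set $B'$. Outside $B'$, we have $|\Df_N(t)|\lesssim m+\log N$. On $B'$, Cauchy--Schwarz gives
\[
\int_{B'}|\Df_N(t)|\,F_N^0\leq e^m\big(\E|\Df_N(t)|^2\big)^{1/2}\,\Pb(B')^{1/2}\lesssim e^mNe^{-m'/2}=1.
\]
Inserting these bounds in \eqref{eq:Ht} proves (ii). The last assertion of the corollary is (i) with $m=N^\theta$.\qed

\subsection{Tails of linear statistics}
We prove Corollary \ref{cor:tail}. We may assume that $t=T$. In this subsection, constants may also depend on $\psi$.

We first solve \eqref{eq:dual}. After an integration by parts in $v'$, its nonlocal term becomes
\[
-\int K(x'-x)\cdot\nabla_vf_s(z')\,\psi_s(z')\,dz'.
\]
By \eqref{eq:H} and $K\in L^1$, this is a bounded operator on $C_b^2$, uniformly in $s$. The characteristic flow of \eqref{eq:VP} has bounded first and second derivatives. Iterating Duhamel's formula along the characteristics therefore gives a unique solution that is bounded in $C_b^2$. The nonlocal term does not depend on $v$, so differentiating \eqref{eq:dual} in $v$ shows that $|\p_s\nabla_v\psi_s|\lesssim\jp v$. Thus $\nabla_v\psi_s$ is a constant multiple of an admissible field.

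Equations \eqref{eq:New} and \eqref{eq:VP} give
\begin{align*}
\frac d{ds}\int\psi_s\,d(\mu_N^s-f_s)&=\int(\p_s\psi_s+v\cdot\nabla_x\psi_s)\,d(\mu_N^s-f_s)\\
&\quad+\iint_{x\neq x'}\nabla_v\psi_s(z)\cdot K(x-x')\,d\big((\mu_N^s)^{\otimes2}-f_s^{\otimes2}\big).
\end{align*}
Expand the last measure in powers of $\mu_N^s-f_s$. The linear terms cancel by \eqref{eq:dual}, which leaves
\begin{equation}\label{eq:lin}
\int\psi\,d(\mu_N^T-f_T)=\int\psi_0\,d(\mu_N^0-f_0)+\frac1N\int_0^T\Qf_s[\nabla_v\psi_s](Z(s))\,ds.
\end{equation}

Choose $\theta\in(2\gamma,\frac1{16})$. By Theorem \ref{thm:main}, there is a constant $C\geq1$ such that $T_{CN^\theta}=T$ with probability at least $1-e^{-N^\theta}$. Apply Proposition \ref{prop:com} with $m=CN^\theta$. Outside an event of probability $2e^{-N^\theta}$, the last term in \eqref{eq:lin} is then $O(N^{\theta-1})$.

Let $Y_N=\sigma^{-1}\sqrt N\int\psi_0\,d(\mu_N^0-f_0)$, and let $\epsilon_N=C'N^{\theta-1/2}$ with $C'$ sufficiently large. We have shown that
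\[
\Pb(Y_N\geq y+\epsilon_N)-2e^{-N^\theta}\leq\Pb\Big(\sqrt N\int\psi\,d(\mu_N^T-f_T)\geq\sigma y\Big)\leq\Pb(Y_N\geq y-\epsilon_N)+2e^{-N^\theta}.
\]
The variable $Y_N$ is a normalized sum of bounded independent variables, so \eqref{eq:Cramer} applies to it. Uniformly for $0\leq y\leq N^\gamma$, we have $(1+y)\epsilon_N\to0$, and hence $\overline\Phi(y\pm\epsilon_N)=(1+o(1))\overline\Phi(y)$. Since $2\gamma<\theta$, we also have $e^{-N^\theta}=o(\overline\Phi(N^\gamma))$. Dividing by $\overline\Phi(y)$ completes the proof.\qed

\end{document}
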